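\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\par\medskip\noindent{\it Step #1.}}

\begin{document}

\title{Torelli signs of a space Cremona transformation}
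\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every non-hyperelliptic curve we attach a character of the Cremona group
of $\PP^3_{\C}$. Among three applications, we show that the least degree of a
transformation which is not a product of conjugates of linear maps is three.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Blanc, Lamy and Zimmermann [BLZ] proved that the Cremona group
$\Cr_n=\Bir(\PP^n_{\C})$ is not perfect for $n\ge3$. In particular, the normal
subgroup $N\subset\Cr_3$ generated by $\PGL_4(\C)$ is a proper subgroup.
This contrasts with the plane, where every Cremona transformation is a product
of conjugates of linear maps. Their basic examples of elements outside $N$ are
dilatations
$$
\delta_f:(x,y,z)\longmapsto\bigl(x,\,y,\,f(x,y)\,z\bigr).
$$
Their proof uses the relations among Sarkisov links and the boundedness of Fano
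varieties. It requires the gonality of the curve $f=0$ to exceed a constant
which comes from boundedness. Zikas [Zi] later found explicit involutions
outside $N$, also through the Sarkisov program. The smallest of them has degree
$19$, and we know of no earlier example of lower degree. These methods leave
two questions open.

\medskip\noindent
{\bf Question I.} {\it For which curves $C$ is $\delta_f\notin N$ for every
plane model $f=0$ of $C$? For which smooth plane curves is $\delta_f\notin N$?}

\medskip\noindent
{\bf Question II.} {\it What is the least degree of an element of
$\Cr_3\setminus N$? Does the classical cubo-cubic transformation belong to
$N$?}

\medskip
In this note we answer both, by means of a family of characters which we call
the Torelli signs. Let $\mathcal C$ be the set of isomorphism classes of
smooth projective non-hyperelliptic curves, all of which have genus at least
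$3$. We construct a surjective homomorphism
$$
\eps=(\eps_C)_{C\in\mathcal C}:\ \Cr_3\longrightarrow
\bigoplus_{C\in\mathcal C}\Z/2
$$
which sends $\delta_f$ to the basis vector $[C]$ whenever $f=0$ is a plane model
of $C\in\mathcal C$ (Theorems 2.2 and 3.2). The homomorphism $\eps$ is defined on
the birational group of any rationally connected threefold. Its construction
uses neither the minimal model program nor weak factorization.

Here is the idea. If $C$ is not hyperelliptic, then $-1$ is not induced on its
Jacobian by an automorphism of $C$. So a factor $J(C)$ of an intermediate
Jacobian has two orientations. We show in \S1 that a factor which does not occur
on a given model has a preferred orientation over that model (Theorem 1.4). The
geometric statement behind this is proved in Appendix A. A birational map
reverses only finitely many preferred orientations, and in \S2 we define
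$\eps_C$ as the parity of their number.

Our tools come from Clemens and Griffiths [CG]. Lin and Shinder [LS] obtained
characters of Cremona groups by counting the centres of blow-ups. They used
intermediate Jacobians to show that these characters vanish for complex
threefolds; the sign is information which that count forgets. The same sign in
the Torelli theorem obstructs rationality over non-closed fields in the work of
Benoist and Wittenberg [BW], and linearizability in that of Ciurca, Tanimoto and
Tschinkel [CTT]. Actions of birational groups which preserve a set up to finitely
many elements were studied, for sets of divisors, in [CC] and [LU].

There are three applications.

The first answers Question I. A curve has a plane model with $\delta_f\in N$ if
and only if it is rational, elliptic or hyperelliptic. For a smooth plane curve
of degree $d$, we have $\delta_f\in N$ if and only if $d\le3$ (Corollary 3.3).

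The second concerns Frumkin's filtration of $\Cr_3$ by the genus. The normal
closures of its terms increase strictly at every step from genus $2$ on
(Corollary 3.4).

The third answers Question II. Every transformation of degree at most $2$ lies in
$N$. On the other hand, the cubo-cubic transformation centred at a smooth curve
is not even a product of commutators (Theorem 4.1).

The non-simplicity of $\Cr_3$, of which we obtain a short proof, is due to [BLZ].
We do not determine the abelianization of $\Cr_3$, and we do not claim that
$\eps$ recovers the homomorphisms of [BLZ] and [Zi].

\section{Oriented Jacobian factors}

This section leads up to Theorem 1.4. We work over $\C$, and smooth curves are
projective and connected. In \S1 and \S2, we fix a smooth projective rationally
connected threefold $X$.

A {\it model} is a smooth projective threefold $W$ with a birational map
$\alpha_W:W\dashrightarrow X$, taken up to isomorphism over $X$. We write
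$V\ge W$ if $\alpha_W^{-1}\alpha_V$ is a morphism. We call $V$ a {\it tower}
over $W$ if this morphism is a composite of blow-ups of points and smooth
curves. By Hironaka [Hi], for any two models $V$ and $W$ there is a tower $T$
over $W$ with $T\ge V$.

Put $H(W)=H^3(W,\Z)/\text{torsion}$, with its intersection form and its Hodge
structure. Since $h^{1,0}(W)=h^{3,0}(W)=0$, these data define a principally
polarized abelian variety, the intermediate Jacobian of $W$. By a {\it factor}
of $H(W)$ we mean a non-zero Hodge substructure which is an orthogonal direct
summand and is indecomposable for orthogonal direct sums. We use the following
classical facts.

\begin{theorem} {\rm ([CG, \S3] for 1) and 2); [Mi, Theorem 12.1] for 3))}
\begin{enumerate}
\item[1)] $H(W)$ has finitely many factors and is their orthogonal direct sum.
For a smooth curve $\Gamma$ of positive genus, the polarized Hodge structure
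$H^1(\Gamma,\Z)$ is indecomposable.
\item[2)] If $V\ge W$, pull-back identifies $H(W)$ with an orthogonal direct
summand of $H(V)$. The complement is zero for the blow-up of a point. Suppose
that $V=\Bl_\Gamma W$ for a smooth curve $\Gamma$, with exceptional divisor
$j:E\hookrightarrow V$ and ruling $\pi:E\to\Gamma$. Then
$$
\gamma_\Gamma:=j_*\pi^*:H^1(\Gamma,\Z)\longrightarrow H(V)
$$
is an isomorphism onto the complement, and
$(\gamma_\Gamma a,\gamma_\Gamma b)=-(a,b)$.
\item[3)] A smooth curve $C$ of genus at least $2$ is determined by the
polarized Hodge structure $H^1(C,\Z)$. If $C$ is not hyperelliptic, the group of
Hodge isometries of $H^1(C,\Z)$ is the direct product of $\Aut(C)$ and
$\{\pm1\}$.
\end{enumerate}
\end{theorem}

We regard all the $H(W)$ as subgroups of their direct limit $H$. From now on,
$C$ denotes a curve in $\mathcal C$.

\begin{definition}
A {\it $C$-embedding} into $H(W)$ is a morphism of Hodge structures
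$\iota:H^1(C,\Z)(-1)\to H(W)$ with $(\iota a,\iota b)=-(a,b)$.
Two $C$-embeddings $\iota,\iota'$ are {\it equivalent} if
$\iota'=\iota\circ\sigma^*$ for some $\sigma\in\Aut(C)$. An equivalence class is
called an {\it oriented factor}. We write $\F_C(W)$ for the set of oriented
factors, and put $\F_C=\bigcup_W\F_C(W)$.
\end{definition}

The image of a $C$-embedding is unimodular, so it is a factor. By Theorem 1.1
3), each factor arising in this way is the image of exactly two classes,
$[\iota]$ and $-[\iota]:=[-\iota]$. Thus $\F_C(W)$ is finite, and $\{\pm1\}$ acts
freely on $\F_C$.

We say that an element of $\F_C$ is {\it positive over $W$} if it has the form
$$
[\gamma_\Gamma\circ u^*]\in\F_C(\Bl_\Gamma V),
$$
where $V\ge W$ is any model, $\Gamma\subset V$ is a smooth curve, and
$u:\Gamma\to C$ is an isomorphism. Let $P_C(W)$ be the set of these elements.
By definition,
\begin{equation}\label{mono}
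P_C(V)\subset P_C(W)\qquad\text{if } V\ge W .
\end{equation}

The main point is that, over a fixed model, a factor determines the divisor
which created it. The proof is given in Appendix A.

\begin{proposition}
Let $V_1,V_2\ge W$, and let $\Gamma_i\subset V_i$ be smooth curves of positive
genus. Suppose that $\gamma_{\Gamma_1}$ and $\gamma_{\Gamma_2}$ have the same
image in $H$. Then the exceptional divisors over $\Gamma_1$ and $\Gamma_2$
define the same valuation of $\C(X)$. Moreover, there is an isomorphism
$v:\Gamma_2\to\Gamma_1$ with $\gamma_{\Gamma_1}=\gamma_{\Gamma_2}\circ v^*$.
\end{proposition}

\begin{theorem}
For every model $W$, there is a disjoint decomposition
$$
\F_C=\F_C(W)\ \sqcup\ P_C(W)\ \sqcup\ -P_C(W).
$$
\end{theorem}

\begin{proof}
Any $[\iota]\in\F_C$ belongs to $\F_C(T)$ for some tower $T$ over $W$. By Theorem
1.1 1) and 2), the image of $\iota$ either lies in $H(W)$ or equals the image of
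$\gamma_\Gamma$ for a centre $\Gamma$ of the tower. In the second case, Theorem
1.1 3) gives an isomorphism $u:\Gamma\to C$ with
$[\iota]=\pm[\gamma_\Gamma u^*]$. So the three sets cover $\F_C$.

The image of an element of $\pm P_C(W)$ is orthogonal to $H(W)$. Hence the first
set meets neither of the others.

Suppose that $P_C(W)$ meets $-P_C(W)$. After absorbing an automorphism of $C$
into $u_2$, we get an equality
$\gamma_{\Gamma_1}u_1^*=-\gamma_{\Gamma_2}u_2^*$, where $\Gamma_i\subset V_i$ and
$V_i\ge W$. Proposition 1.3 gives $v^*u_1^*=-u_2^*$. Then the automorphism
$u_1vu_2^{-1}$ of $C$ acts on $H^1(C,\Z)$ by $-1$. This contradicts Theorem 1.1
3).
\end{proof}

\section{Torelli signs of a birational map}

In this section we define $\eps$ and give a rule for computing it.

The group $\Bir(X)$ acts on the ordered set of models: $\varphi W$ is the variety
$W$ with the map $\varphi\circ\alpha_W$. The identifications $H(W)=H(\varphi W)$
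are compatible with pull-backs. So $\Bir(X)$ acts on $H$ and on $\F_C$. This
action commutes with $-1$, and $\varphi P_C(W)=P_C(\varphi W)$.

\begin{definition}
An {\it orientation} is a subset $s\subset\F_C$ such that $\F_C=s\sqcup-s$ and
$s\supset P_C(W)$ for some model $W$.
\end{definition}

By Theorem 1.4, every $P_C(W)$ is contained in an orientation. Let
$s\supset P_C(W)$ and $s'\supset P_C(W')$ be orientations, and choose
$V\ge W,W'$. Both $s$ and $s'$ contain $P_C(V)$ by \eqref{mono}. Hence, by
Theorem 1.4 again,
\begin{equation}\label{finite}
s\setminus s'\subset\F_C(V).
\end{equation}
We may therefore put
$$
d_C(s,s')=|s\setminus s'|\bmod 2 .
$$
This is the parity of the number of orbits of $\{\pm1\}$ in which $s$ and $s'$
make different choices. In particular $d_C$ is symmetric, it is invariant under
$\Bir(X)$, and
\begin{equation}\label{add}
d_C(s,s'')=d_C(s,s')+d_C(s',s'').
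\end{equation}

\begin{theorem} {\bf (The Torelli signs)}
For $\varphi\in\Bir(X)$, the element $\eps_C(\varphi):=d_C(s,\varphi s)$ is
independent of the orientation $s$. It vanishes if $\F_C(V)=\emptyset$ for some
model $V$ which resolves $\varphi$. The $\eps_C$ define a homomorphism
$$
\eps:\Bir(X)\longrightarrow\bigoplus_{C\in\mathcal C}\Z/2 .
$$
\end{theorem}

\begin{proof}
If $s'$ is another orientation, \eqref{add} gives
$$
d_C(s',\varphi s')=d_C(s',s)+d_C(s,\varphi s)+d_C(\varphi s,\varphi s')
=d_C(s,\varphi s).
$$
In the same way,
$$
\eps_C(\varphi\psi)=d_C(s,\varphi s)+d_C(\varphi s,\varphi\psi s)
=\eps_C(\varphi)+\eps_C(\psi).
$$
To say that $V$ resolves $\varphi$ means that $V\ge X$ and $V\ge\varphi^{-1}X$.
Choose $s\supset P_C(X)$. If $\F_C(V)$ is empty, then $s=\varphi^{-1}s$ by
\eqref{finite}, so $\eps_C(\varphi)=0$. For a given $V$, this applies to all but
finitely many $C$, by Theorem 1.1.
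\end{proof}

If $H(W)=0$, then $P_C(W)$ is itself an orientation. For two such models we write
$d_C(W,W')=d_C(P_C(W),P_C(W'))$, so that $\eps_C(\varphi)=d_C(W,\varphi W)$.

\begin{lemma}
Let $W,W'$ be models with $H(W)=H(W')=0$. Suppose that
$$V=\Bl_\Gamma W=\Bl_{\Gamma'}W'$$
for smooth curves $\Gamma,\Gamma'$, and that the exceptional divisors
$\pi:E\to\Gamma$ and $\pi':E'\to\Gamma'$ are distinct. For a general
$p\in\Gamma'$, consider the divisor $T(p)=\pi_*\bigl(E\cdot\pi'^{-1}(p)\bigr)$ on
$\Gamma$. Assume that there are a morphism $u:\Gamma'\to\Gamma$ and a divisor
$D_0$ with
$$
T(p)\sim u(p)+D_0 .
$$
Then $d_C(W,W')=1$ if $\Gamma\simeq C$, and $d_C(W,W')=0$ otherwise.
\end{lemma}

\begin{proof}
Both $\gamma_\Gamma$ and $\gamma_{\Gamma'}$ are isomorphisms onto $H(V)$. If
$\Gamma\not\simeq C$, then $\F_C(V)$ is empty, and \eqref{finite} applies. So we
may assume that $\Gamma=C$.

Let $j':E'\hookrightarrow V$ be the inclusion, and put $\rho'=\pi'_*j'^*$. Since
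$E'$ has degree $-1$ on the fibres of $\pi'$, we have
$\rho'\gamma_{\Gamma'}=-1$. Hence
$\gamma_\Gamma=-\gamma_{\Gamma'}\circ(\rho'\gamma_\Gamma)$.

The map $\rho'\gamma_\Gamma:H^1(\Gamma,\Z)\to H^1(\Gamma',\Z)$ is the action of
the correspondence $(\pi,\pi')_*(E\cdot E')$. This action depends only on the
induced homomorphism of Jacobians, which sends $p-q$ to
$T(p)-T(q)\sim u(p)-u(q)$. So $\rho'\gamma_\Gamma=u^*$, and
$$
\gamma_\Gamma=-\gamma_{\Gamma'}\circ u^* .
$$
In particular $u^*$ is an isometry, so $u$ has degree one. Now
$\F_C(V)=\{\pm[\gamma_\Gamma]\}$, where $[\gamma_\Gamma]\in P_C(W)$ and
$-[\gamma_\Gamma]\in P_C(W')$. By \eqref{finite}, the two orientations differ in
exactly one orbit.
\end{proof}

\section{De Jonqui\`eres maps and hyperelliptic curves}

From now on $X=\PP^3$, with affine coordinates $x,y,z$. In this section we compute
$\eps$ on de Jonqui\`eres maps (Theorem 3.2) and answer Question I. Since
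$\PGL_4(\C)$ is perfect, we have
\begin{equation}\label{incl}
N\subset[\Cr_3,\Cr_3]\subset\ker\eps .
\end{equation}

Put $K=\C(x,y)$. A {\it de Jonqui\`eres map} is an element of the subgroup
$\PGL_2(K)\rtimes\Cr_2$ of $\Cr_3$, that is, a map
$$
\varphi:(x,y,z)\longmapsto\Bigl(\sigma(x,y),\ \frac{az+b}{cz+d}\Bigr),
\qquad \sigma\in\Cr_2,\quad a,b,c,d\in K,\quad ad\ne bc .
$$
We call $ad-bc$ its {\it determinant}; it is well defined up to squares.

We first collect some elements of $N$. We shall repeatedly use the following
remark: a simple subgroup of $\Cr_3$ which contains a non-trivial linear map is
contained in $N$.

\begin{lemma}
\begin{enumerate}
\item[1)] $N$ contains $\PSL_2(K)$ and $\Cr_2$. Hence a de Jonqui\`eres map with
determinant $f$ is congruent to $\delta_f$ modulo $N$, and
$\delta_{f\circ\sigma}\equiv\delta_f$ for $\sigma\in\Cr_2$.
\item[2)] If $0\ne f\in\C(x)[y]$ has degree at most $2$ in $y$, then
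$\delta_f\in N$.
\item[3)] Let $F$ be a ternary form of degree $n$. If the curve $F=0$ has a point
of multiplicity at least $n-2$, then $\delta_{F(x,y,1)}\in N$. This applies
whenever $n\le3$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it 1):} The simple groups $\PSL_2(K)$ and $\PGL_3(\C)\subset\Cr_2$ contain
translations of $\C^3$, so they lie in $N$. The standard involution $(1/x,1/y)$
is conjugate to $(-x,-y)$. Thus $\Cr_2\subset N$ by the Noether--Castelnuovo
theorem.

{\it 2):} If $f\in\C(x)$ or $f=y$, then $\delta_f$ involves only two coordinates.
It is then conjugate to an element of $\Cr_2$, and lies in $N$. Using this, the
identity $\delta_{ff'}=\delta_f\delta_{f'}$ and a substitution
$y\mapsto y+b(x)$, we reduce to the case $f=y^2-g$ with $g\in\C(x)$.

Put $w=f/z$. Then $\C(x,y,z)$ is the function field of the quadric $y^2-zw=g$
over $\C(x)$. The group $\SO_3(\C)$ of the form $y^2-zw$ acts faithfully on this
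field. It is simple, and it contains the linear maps $(x,y,\lambda z)$. So it
lies in $N$. Its element $(y,z,w)\mapsto(-y,w,z)$ is the de Jonqui\`eres map
$(x,-y,f/z)$, whose determinant is $-f$. Now apply 1).

{\it 3):} A projective change of coordinates $\sigma$ transforms $F(x,y,1)$ into
the new affine equation times a power of a linear function. By 1) and 2), we may
therefore assume that the point is $(0:1:0)$. Then $F(x,y,1)$ has degree at most
$2$ in $y$.
\end{proof}

\begin{theorem}
Let $\varphi$ be a de Jonqui\`eres map with determinant $f$. Then, for every
$C\in\mathcal C$,
$$
\eps_C(\varphi)=\sum_{D}\ord_D(f)\ \bmod 2,
$$
where $D$ runs over the irreducible curves in $\PP^2$ which are birational to $C$.
In particular, $\eps:\Cr_3\to\bigoplus_{C\in\mathcal C}\Z/2$ is surjective.
\end{theorem}

\begin{proof}
By Lemma 3.1 1) and \eqref{incl}, we may assume that $\varphi=\delta_f$. Choose a
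composite of point blow-ups $S\to\PP^2$ such that all components $\Gamma_i$ of
$\dv_S(f)=\sum n_i\Gamma_i$ are smooth.

For a divisor $A$ on $S$, put $W_A=\PP(\mathcal O_S\oplus\mathcal O_S(A))$. The
canonical rational section of $\mathcal O_S(A)$ makes $W_A$ a model. We have
$H(W_A)=0$, because $S$ has no odd cohomology. Multiplication by $f$ is an
isomorphism $\mathcal O_S(\dv_S f)\to\mathcal O_S$. Hence $W_{\dv_S f}$ is the
model $\delta_f^{\pm1}W_0$, the sign depending on the convention for $\PP$. In
either case,
$$
\eps_C(\delta_f)=d_C(W_0,W_{\dv_S f}).
$$

Let $\Gamma\subset S$ be a smooth curve with local equation $t$. The map
$W_A\dashrightarrow W_{A+\Gamma}$ is locally $z\mapsto t^{\pm1}z$. It is the
elementary transformation which blows up a section over $\Gamma$ and contracts the
strict transform $E'$ of the ruled surface over $\Gamma$ onto a section over
$\Gamma$ in $W_{A+\Gamma}$. The exceptional divisor $E$ of the blow-up meets each
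fibre of $E'$ transversally in one point. If both centres are identified with
$\Gamma$, this says that $T(p)=p$. By Lemma 2.3, $d_C(W_A,W_{A+\Gamma})=1$
exactly when $\Gamma\simeq C$.

It follows from \eqref{add} that $\eps_C(\delta_f)=\sum_{\Gamma_i\simeq C}n_i$.
The exceptional curves of $S\to\PP^2$ are rational, so this is the stated formula.
Every curve has a plane model, so $\eps$ is surjective.
\end{proof}

By a {\it plane model} of a curve we mean an irreducible $f\in\C[x,y]$ whose zero
set is birational to the curve.

\begin{corollary}
\begin{enumerate}
\item[1)] If $C\in\mathcal C$, then $\delta_f\notin[\Cr_3,\Cr_3]$ for every plane
model $f$ of $C$. Every rational, elliptic or hyperelliptic curve has a plane
model with $\delta_f\in N$.
\item[2)] If $f$ is the affine equation of a smooth plane curve of degree $d$,
then $\delta_f\in N$ if and only if $d\le3$.
\item[3)] If $f$ is the affine equation of a plane quartic, then $\delta_f\in N$
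if and only if the quartic is singular.
\end{enumerate}
\end{corollary}

\begin{proof}
Smooth plane curves of degree at least $4$ belong to $\mathcal C$. So all the
negative assertions follow from Theorem 3.2 and \eqref{incl}. For the positive
assertion in 1), apply Lemma 3.1 2) to a model $y^2-g(x)$. For those in 2) and 3),
apply Lemma 3.1 3).
\end{proof}

\noindent
{\bf Remark.} By 1), the index set $\mathcal C$ cannot be enlarged. For a curve
outside $\mathcal C$, no character of $\Cr_3$ satisfies the formula of Theorem
3.2.

\medskip
Every surface contracted by an element of $\Cr_3$ is birational to
$\Gamma\times\PP^1$ for some smooth curve $\Gamma$. Let $G_g$ be the set of
transformations for which all these curves have genus at most $g$. By Frumkin
[Fr], in the form given by Lamy [La], $G_g$ is a subgroup, and each of its elements
is resolved by a tower over $\PP^3$ whose centres are points and curves of genus
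at most $g$. Let $N_g$ be the normal closure of $G_g$ in $\Cr_3$.

\begin{corollary}
The group $\eps(N_g)$ is spanned by the $[C]$ with $C\in\mathcal C$ of genus at
most $g$. Hence $N_g\subsetneq N_{g+1}$ for every $g\ge2$, and $N_{g+1}/N_g$ is
uncountable.
\end{corollary}

\begin{proof}
If $C$ has genus greater than $g$, then $\F_C(V)$ is empty for a tower $V$ as
above. So $\eps_C(N_g)=0$ by Theorem 2.2. Suppose that $C$ has genus at most $g$,
and let $f$ be a plane model of $C$. The map $\delta_f$ can contract only the
cylinder $f=0$ and the plane at infinity. So $\delta_f\in G_g$, and
$\eps(\delta_f)=[C]$. Finally, $\mathcal C$ contains uncountably many curves of
each genus at least $3$.
\end{proof}

\section{Transformations of small degree}

In this section we answer Question II.

Let $\Gamma\subset\PP^3$ be a smooth non-hyperelliptic curve of genus $3$ and
degree $6$. The cubics containing $\Gamma$ define a birational map
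$\varphi_\Gamma$ of $\PP^3$, the {\it cubo-cubic transformation}. It is resolved
by $V=\Bl_\Gamma\PP^3$, and the resulting second morphism $V\to\PP^3$ is the
blow-up of a smooth curve $\Gamma'$ (see [Ka] and [BL]).

\begin{theorem}
\begin{enumerate}
\item[1)] Every element of $\Cr_3$ of degree at most $2$ belongs to $N$.
\item[2)] For every $C\in\mathcal C$ of genus $3$, there is a de Jonqui\`eres map
$\varphi$ of degree $3$ with $\eps(\varphi)=[C]$.
\item[3)] $\eps(\varphi_\Gamma)=[\Gamma]$.
\end{enumerate}
In particular, the least degree of an element outside $N$ is $3$, and so is the
least degree of an element outside $[\Cr_3,\Cr_3]$.
\end{theorem}

\begin{proof}
{\it 1):} This is proved in Appendix B.

{\it 2):} Let $F(x_0,x_1,x_2)$ be a quartic form defining $C$. Write the binary
form $F(x_0,x_1,0)$ as a product $qq'$ of two quadratic forms. Then
$F=qq'-x_2c$ for a cubic form $c$. Put $g=x_2x_3+q$ and
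$$
\varphi=(x_0g:x_1g:x_2g:x_3q'+c).
$$
In the chart $x_2=1$, this map fixes $x$ and $y$, and it sends $z$ to
$(q'z+c)/(z+q)$. Its determinant is $F(x,y,1)$. So $\eps(\varphi)=[C]$ by Theorem
3.2. Its degree is at most $3$, and hence exactly $3$ by 1).

{\it 3):} Let $h$ be the class of a plane in the source, and let $E,E'\subset V$
be the exceptional divisors. Let $e$ be the fibre of $E'$ over a general point
$p\in\Gamma'$. We have
$$
(3h-E)\cdot e=0,\qquad (4h-E)\cdot e=-K_V\cdot e=1 .
$$
Thus $h\cdot e=1$ and $E\cdot e=3$. In particular $E\ne E'$. The curve $e$ is the
strict transform of a line $\ell$, and $T(p)$ is the divisor $\ell\cap\Gamma$, of
degree $3$.

The planes through $\ell$ show that $h^0(\Gamma,h-T(p))\ge2$. The divisor
$h-T(p)$ has degree $3$. By Riemann--Roch, the class $K_\Gamma-h+T(p)$, which has
degree $1$, is therefore effective. So the morphism
$\Gamma'\to\operatorname{Pic}^1(\Gamma)$ given by this class factors through a
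morphism $u:\Gamma'\to\Gamma$, and
$$
T(p)\sim u(p)+h-K_\Gamma .
$$
Now apply Lemma 2.3 to the models $\PP^3$ and $\varphi_\Gamma^{-1}\PP^3$.
\end{proof}

For example, the cubic transformation
$$
(x,y,z)\longmapsto\Bigl(x,\ y,\ \frac{xyz-y^3-x}{z+x^2}\Bigr)
$$
has determinant $x^3y+y^3+x$, the equation of the Klein quartic. It is not a
product of commutators in $\Cr_3$.

\appendix
\section{Proof of Proposition 1.3}

In this appendix, cohomology has rational coefficients. Let $E$ be a prime divisor
on a model $T$, with resolution $\widetilde E$. Put $H^1(E):=H^1(\widetilde E)$,
and let
$$
\gamma_E:H^1(E)\longrightarrow H^3(T)
$$
be the Gysin map. The space $H^1(E)$ depends only on the function field of $E$. We
use the same letter for $E$ and for its strict transforms.

Let $g:T\to T'$ be a morphism of models. If $E$ is not $g$-exceptional, then
$g_*\gamma_E=\gamma_E$. If $E$ is $g$-exceptional, then $g_*\gamma_E=0$, because
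this map factors through $H_3(g(E))=0$. We also use the following theorem of
Deligne [De, Corollaire 8.2.8]:

\medskip\noindent
$(*)$ {\it If a class in $H^3(T)$ vanishes on the complement of a divisor, then it
is a sum of classes $\gamma_E(b_E)$, where $E$ runs over the components of that
divisor.}

\medskip
The proof has four steps.

\step{1} Let $T\ge W$. Then the map
$\sum\gamma_E:\bigoplus_E H^1(E)\to H^3(T)$ is injective, where $E$ runs over the
prime divisors of $T$ which are exceptional over $W$.

\begin{proof}
Suppose that $\sum\gamma_E(b_E)=0$. If $T$ is a tower over $W$, we argue by
induction on its length. Pushing forward along the last blow-up shows that $b_E=0$
for every $E$ other than the last exceptional divisor. For that divisor, $\gamma_E$
is injective by Theorem 1.1 2).

In general, choose $g:T_1\to T$ with $T_1$ a tower over $W$. Let
$\xi=\sum\gamma_E(b_E)\in H^3(T_1)$. Then $g_*\xi=0$. Since $T$ is smooth, the
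exceptional locus of $g$ is a divisor, and $g$ maps its complement isomorphically
onto an open subset of $T$. So $\xi$ vanishes on this complement. By $(*)$, we have
$\xi=\sum\gamma_F(c_F)$, where the $F$ are $g$-exceptional. These $F$ are
exceptional over $W$ and differ from the $E$. The case of a tower now gives
$b_E=0$.
\end{proof}

In Steps 2 and 3, we take $V\ge W$ and $B=\Bl_\Gamma V$, with exceptional divisor
$\pi:E\to\Gamma$. We also take a morphism of models $g:T\to B$. Let $I(E)$ be the
set of components of the divisor $g^{-1}(E)$ other than $E$. They are all
$g$-exceptional.

\step{2} For $a\in H^1(\Gamma)$, there are classes $b_F$ such that
$$
g^*\gamma_\Gamma(a)=\gamma_E(\pi^*a)+\sum_{F\in I(E)}\gamma_F(b_F).
$$

\begin{proof}
The left side vanishes outside $g^{-1}(E)$. By $(*)$, it has the stated form, with
some $b_E$ in place of $\pi^*a$. Applying $g_*$, we get
$\gamma_E(\pi^*a)=\gamma_E(b_E)$ on $B$. Hence $b_E=\pi^*a$.
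\end{proof}

\step{3} Let $k(F)$ be the coefficient of $F$ in the relative canonical divisor
$K_{T/W}$. Then $k(F)>k(E)$ for every $F\in I(E)$.

\begin{proof}
We have $K_{T/W}=K_{T/B}+g^*K_{B/W}$. Since $B$ is smooth, $F$ occurs in $K_{T/B}$
with positive coefficient. Since $W$ is smooth, $K_{B/W}$ is effective, so
$K_{B/W}\ge k(E)E$. Finally $g^*E\ge F$. Therefore $k(F)\ge1+k(E)$.
\end{proof}

\step{4} Proposition 1.3 holds.

\begin{proof}
Let $\pi_i:E_i\to\Gamma_i$ be the exceptional divisors, and let $T$ dominate both
$\Bl_{\Gamma_i}V_i$. Take a non-zero $a_1\in H^1(\Gamma_1)$. By assumption,
$\gamma_{\Gamma_1}(a_1)=\gamma_{\Gamma_2}(a_2)$ in $H^3(T)$ for some non-zero
$a_2\in H^1(\Gamma_2)$. Expand both sides by Step 2. All the divisors which occur
are exceptional over $W$. By Step 1, the two expansions agree term by term.

Suppose that $E_1\ne E_2$ on $T$. The coefficient $\pi_1^*a_1$ of $E_1$ is not
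zero, so $E_1\in I(E_2)$. In the same way $E_2\in I(E_1)$. Step 3 gives
$k(E_1)>k(E_2)>k(E_1)$, which is absurd. Hence $E_1=E_2$ on $T$, and
$\pi_1^*a_1=\pi_2^*a_2$.

The curves $\Gamma_i$ have positive genus. So the birational map
$E_2\dashrightarrow E_1$ preserves the rulings, and it induces an isomorphism
$v:\Gamma_2\to\Gamma_1$. This $v$ does not depend on $a_1$, and $a_2=v^*a_1$. Thus
$\gamma_{\Gamma_1}=\gamma_{\Gamma_2}\circ v^*$.
\end{proof}

\section{Quadratic transformations}

Here we prove Theorem 4.1 1). The quadratic transformations of $\PP^3$ were
classified by Pan, Ronga and Vust [PRV]. We need only a rough division into three
cases, which we derive directly.

\begin{proposition}
Every $\varphi\in\Cr_3$ of degree $2$ belongs to $N$.
\end{proposition}

The map $\varphi$ is given by a four-dimensional vector space $\Lambda$ of
quadratic forms without a common factor. Let $B$ be its base scheme, so that
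$\dim B\le1$.

\step{1} If $B$ contains a line, then $\varphi\in N$.

\begin{proof}
Let $\Pi_t$, $t\in\PP^1$, be the planes through the line. On a general $\Pi_t$, the
map $\varphi$ is given by linear forms, and it is birational onto its image. So it
maps $\Pi_t$ linearly and isomorphically onto a plane $\Pi'_t$. Since $\varphi$ is
birational, a general point of $\PP^3$ lies on $\Pi'_t$ for exactly one $t$. Thus
$t\mapsto\Pi'_t$ is an isomorphism onto a line in the dual space.

After composing with linear maps, we may assume that $\Pi_t=\Pi'_t=\{x=t\}$. Then
$\varphi$ belongs to $\PGL_3(\C(x))$, acting on $(y,z)$. The subgroup
$\PSL_3(\C(x))$ is simple and contains translations, so it lies in $N$. Together
with the maps $\delta_f$, $f\in\C(x)^*$, it generates $\PGL_3(\C(x))$. These maps
lie in $N$ by Lemma 3.1 2).
\end{proof}

\step{2} If $B$ contains an irreducible curve which is not a line, then
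$\varphi\in N$.

\begin{proof}
An irreducible curve which spans $\PP^3$ lies on at most three independent
quadrics. So our curve lies in a plane. It is a conic, since otherwise that plane
would be a common factor of $\Lambda$.

The quadrics through the conic define a birational map
$\psi:\PP^3\dashrightarrow Q$ onto a smooth quadric $Q\subset\PP^4$. Its inverse is
the projection from a point $p\in Q$. The map $\varphi$ is $\psi$ followed by the
projection from a point $p'$. We have $p'\in Q$, because $\varphi$ is birational.

Choose $g\in\Aut(Q)=\SO_5(\C)$ with $g(p')=p$. Then $\varphi$ differs from
$\psi^{-1}g\psi$ by a linear map. The group $\psi^{-1}\Aut(Q)\psi$ is simple, and
the stabilizer of $p$ acts linearly. Hence this group lies in $N$.
\end{proof}

\step{3} If $B$ is finite, then $\varphi\in N$.

\begin{proof}
Three general members of $\Lambda$ cut out a scheme $Z$ of length $8$. Since
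$\varphi$ is birational, $Z$ is the disjoint union of a reduced point $r\notin B$
and a scheme $Z'$ supported on $B$.

Suppose that, at each point of $B$, the differentials of the members of $\Lambda$
span a space of dimension at least $2$. Near such a point, two general members meet
in a smooth curve, and a general third member generates the ideal of $B$ on that
curve. Hence $Z'=B$. By the Cayley--Bacharach theorem [EGH], a quadric which
contains a subscheme of length $7$ of a complete intersection of three quadrics
contains the whole intersection. So every member of $\Lambda$ vanishes at $r$. This
contradicts $r\notin B$.

Therefore the differentials span a space of dimension at most $1$ at some point of
$B$, which we take to be $(0:0:0:1)$. Up to a linear map,
$$
\varphi=(q_0:q_1:q_2:x_3\ell+q_3),
$$
where $\ell$ is a linear form and the $q_i$ are quadratic forms in $x_0,x_1,x_2$.
Since $\varphi$ is birational, $\ell\ne0$ and $(q_0:q_1:q_2)\in\Cr_2$. In the chart
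$x_2=1$, we see that $\varphi$ is a de Jonqui\`eres map with determinant
$\ell q_2$. This form has degree $3$, so $\varphi\in N$ by Lemma 3.1 1) and 3).
\end{proof}

\end{document}
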